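\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{asm}{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\w}{\omega}
\newcommand{\ind}[1]{\mathbf{1}_{\{#1\}}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title[Optimal CLT rates for strongly mixing sequences]
{Optimal rates of convergence in the central limit theorem for strongly mixing sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Kolmogorov distance between the normal law and the normalized partial sums of a stationary strongly mixing sequence. Tikhomirov's estimates from 1980 miss the Berry--Esseen rate $n^{-1/2}$, even when the mixing is exponential. We find the exact worst-case order of the error, in terms of the marginal tail and the mixing rate, whenever the mixing rate is $O(k^{-p})$ for some $p>2$. In particular, the rate $n^{-1/2}$ holds for all such bounded sequences with positive limiting variance. Under exponential mixing and a third moment, Tikhomirov's factor $\log^2 n$ can be replaced by $o(\log^2 n)$ and by nothing smaller.
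\end{abstract}

\maketitle

\section{Introduction}

Strong mixing, introduced by Rosenblatt \cite{Ros}, is the weakest of the classical mixing conditions. The central limit theorem (CLT) for strongly mixing sequences is well understood \cite{Ibr,DMR}, but its rate of convergence is not. For independent summands with a third moment the error is $O(n^{-1/2})$, and this order has been reached for several kinds of dependent sequences with additional structure \cite{Bo80,Bo82,GH,Rio96,Jir,CSXZ}. Under strong mixing alone the standard estimates are still those of Tikhomirov \cite{Tik}. They exceed $n^{-1/2}$ by a power of $\log n$ when the mixing is exponential, and by a power of $n$ when it is polynomial. To our knowledge it has not been decided whether this loss is real, even for bounded and exponentially mixing variables.

This paper answers the question by proving matching upper and lower bounds. For exponential mixing, the loss is real if the variables have only three moments, and it disappears as soon as $|X_0|^3\log^2(1+|X_0|)$ is integrable. The lower bound adapts the method by which Ahn and Peterson \cite{AP} showed that certain slow quenched CLT rates for random walks in random environments are optimal.

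\subsection{Strongly mixing sequences and previous results}

The strong mixing coefficients of a strictly stationary real sequence $(X_k)_{k\in\Z}$ are
\[
 \alpha(k)=\sup\big\{|P(A\cap B)-P(A)P(B)| : A\in\sigma(X_i,\,i\le 0),\ B\in\sigma(X_i,\,i\ge k)\big\}.
\]
We describe a class of sequences by two envelopes. The first is a sequence $1=a_0\ge a_1\ge\cdots$ tending to zero, and the second is a nonincreasing function $Q:(0,1)\to[0,\infty)$.

\begin{asm}\label{asm:class}
The sequence $(X_k)$ is strictly stationary and $E[X_0]=0$. Moreover, $\alpha(k)\le a_k$ for all $k\ge1$, and $P(|X_0|>Q(u))\le u$ for all $u\in(0,1)$.
\end{asm}

For a given strongly mixing sequence one may take $a_k=\alpha(k)$ for $k\geq 1$ and let $Q$ be the quantile function of $|X_0|$, in which case $\int_0^1Q^q\,du=E[|X_0|^q]$. The mixing rate enters our bounds through
\[
 \ell(u)=\#\{k\ge0: a_k>u\}\quad\text{and}\quad \ell_n(u)=\min\{\ell(u),n\},\qquad u\in(0,1).
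\]
Informally, $\ell(u)$ is the length of time for which the sequence can remember an event of probability $u$.

\begin{asm}\label{asm:CLT}
$\int_0^1\ell\, Q^2\,du<\infty$, and $\sigma^2:=\sum_{k\in\Z}\Cov(X_0,X_k)>0$.
\end{asm}

The first condition makes the series for $\sigma^2$ absolutely convergent. Let $\Phi$ be the standard normal distribution function, and write
\[
 S_n=\sum_{k=1}^nX_k,\qquad V_n=\Var(S_n),\qquad
 \Delta_n=\sup_{x\in\R}\Big|P\Big(\frac{S_n}{\sqrt{V_n}}\le x\Big)-\Phi(x)\Big|.
\]

\begin{thm}[\cite{DMR}]
If Assumptions \ref{asm:class} and \ref{asm:CLT} hold, then $V_n/n\to\sigma^2$ and $\Delta_n\to0$.
\end{thm}

The basic quantitative result is the following.

\begin{thm}[\cite{Tik}]\label{th:Tik}
Let $(X_k)$ be strictly stationary and centered. Suppose that $\alpha(k)=O(e^{-ck})$ for some $c>0$, that $E[|X_0|^{2+\gamma}]<\infty$ for some $\gamma\in(0,1]$, and that $\sigma^2>0$. Then
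\[
 \Delta_n=O\big(n^{-\gamma/2}\log^{1+\gamma}n\big).
\]
\end{thm}

\begin{rem}
Further moments lower the power of the logarithm in \cite{Tik} but do not remove it. The rate $n^{-1/2}$ was known in the following related settings.
\begin{itemize}
\item Bolthausen \cite{Bo80,Bo82} proved it for functionals of recurrent Markov chains, assuming that $E[|X_0|^q]<\infty$ for some $q>3$ and that the coefficients of the chain satisfy $\sum_kk^{(q+3)/(q-3)}\alpha(k)<\infty$. The proof uses regeneration times. Guo and Peterson \cite{GP} extended it to slower rates under weaker hypotheses.
\item Rio \cite{Rio96} proved it for bounded \emph{uniformly} mixing sequences with $\sum_kk\phi(k)<\infty$.
\item It holds under approximate Markov and smoothness conditions \cite{GH}, for suitable functions of independent variables \cite{Jir}, and for products of random matrices \cite{CSXZ}.
\item Dedecker and Rio \cite{DR} proved it for strongly mixing sequences with $\int_0^1\ell^2Q^3\,du<\infty$, but in the $L^1$ Wasserstein distance. That bound yields only $\Delta_n=O(n^{-1/4})$.
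\end{itemize}
\end{rem}

\subsection{Main results}

The optimal rate turns out to be
\begin{equation}\label{rate}
 \delta_n=\int_0^1\ell_n(u)\,Q(u)^2\min\Big\{\frac{\ell_n(u)Q(u)}{\sqrt n},\,1\Big\}\,du .
\end{equation}
This is the Lindeberg-type functional that appears in Rio's proof of the CLT \cite{Rio95}. For the upper bound we need one more hypothesis.

\begin{asm}\label{asm:poly}
$a_k=O(k^{-p})$ for some $p>2$.
\end{asm}

\begin{thm}\label{th:upper}
Let Assumptions \ref{asm:class}, \ref{asm:CLT} and \ref{asm:poly} hold. Then there is a constant $C<\infty$ such that $\Delta_n\le C\delta_n$ for all $n\ge1$.
\end{thm}

The second result says that this bound is attained for every choice of the envelopes. It does not use Assumption \ref{asm:poly}.

\begin{thm}\label{th:lower}
Let $(a_k)$ and $Q$ be envelopes with $0<\int_0^1\ell\, Q^2\,du<\infty$. Then there are a sequence $(X_k)$ satisfying Assumptions \ref{asm:class} and \ref{asm:CLT} and a constant $c>0$ such that $\Delta_n\ge c\,\delta_n$ for all $n\ge1$.
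\end{thm}

By monotone convergence,
\begin{equation}\label{monotone}
 \sqrt n\,\delta_n\ \uparrow\ \int_0^1\ell^2Q^3\,du\qquad\text{as }n\to\infty.
\end{equation}
Under Assumption \ref{asm:poly}, therefore, the Berry--Esseen rate holds throughout the class if and only if this integral is finite. The following are the main special cases.

\begin{cor}\label{cor:BE}
Let $(X_k)$ be strictly stationary and centered, with $\sigma^2>0$. Then $\Delta_n=O(n^{-1/2})$ under each of the following conditions.
\begin{enumerate}
\item $X_0$ is bounded and $\alpha(k)=O(k^{-p})$ for some $p>2$.
\item $E[|X_0|^q]<\infty$ for some $q\in(3,\infty)$, and $\sum_kk^{(q+3)/(q-3)}\alpha(k)<\infty$.
\item $E[|X_0|^3\log^2(1+|X_0|)]<\infty$ and $\alpha(k)=O(e^{-ck})$ for some $c>0$.
\end{enumerate}
\end{cor}

Part (2) is Bolthausen's theorem without the Markov property. Part (1) is false for $p=2$, as Theorem \ref{th:lower} with $Q\equiv1$ and $a_k=(k+1)^{-2}$ shows. In the setting of Theorem \ref{th:Tik}, on the other hand, the logarithms have to stay.

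\begin{cor}\label{cor:Tik}
Fix $\gamma\in(0,1]$.
\begin{enumerate}
\item The hypotheses of Theorem \ref{th:Tik} imply $\Delta_n=o(n^{-\gamma/2}\log^{1+\gamma}n)$.
\item For any positive sequence $\e_n\to0$, there is a sequence $(X_k)$ satisfying those hypotheses for which
\[
 \limsup_{n\to\infty}\frac{\Delta_n}{\e_n\,n^{-\gamma/2}\log^{1+\gamma}n}=\infty .
\]
\end{enumerate}
\end{cor}

The idea behind Theorem \ref{th:lower} comes from \cite{AP}. Once the environment is frozen, the hitting time of a one-dimensional random walk is a sum of independent variables. A reversed Berry--Esseen inequality, derived from Hall and Barbour \cite{HB}, bounds the error from below by the signed sum of their third moments. Deep traps make this sum large, and all of them contribute with the same sign. We build a strongly mixing sequence from an environment of traps in which a value of size $Q(u)$ is held for $\ell(u)$ steps, a scaling borrowed from the counterexamples to the CLT in \cite{DMR}. The inequality in \cite{AP} concerns one fixed environment, whereas we have to average over environments. We therefore prove a version that keeps the sign of the error (Theorem \ref{th:reverse}).

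The upper bound needs a different argument. To use mixing on the characteristic function of $S_n$ at frequency $t$, one cuts a gap out of the sum, and the gap must be shorter than $t^{-2}$. This costs an additive error of at least $\alpha(t^{-2})$, which does not decrease with $n$. For that reason the classical method stops short of frequencies of order one. We reach these frequencies through stationarity. As in van der Corput's inequality, we average over translates of the window $[1,n]$. The two ends of the window then produce oscillation, and its middle is needed only at low frequencies.

\subsection{Discussion and further questions}

Our results do not cover mixing rates of order $k^{-2}$ or slower. There Theorem \ref{th:lower} still applies, but we have no matching upper bound. In particular, we do not treat bounded sequences for which $\sum_kk\alpha(k)<\infty$ while Assumption \ref{asm:poly} fails. We expect that they behave in the same way.

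\begin{conj}
If Assumptions \ref{asm:class} and \ref{asm:CLT} hold and $\int_0^1\ell^2Q^3\,du<\infty$, then $\Delta_n=O(n^{-1/2})$.
\end{conj}

At $p=2$ the ranges of frequencies that we can handle by our two methods meet with nothing to spare, and both methods lose a small power of $n$. Another question is what happens without stationarity. The averaging over translates is then unavailable, and our proof says nothing at high frequencies.

\section{Notation and preparatory lemmas}

Throughout, $c$ and $C$ are positive constants that may change from line to line. They may depend on the sequence and the envelopes, but not on $n$ or on the frequency $t$. We put $S_0=0$ and $\vp_n(t)=E[e^{itS_n}]$. For $1\le n\le\infty$, with $\ell_\infty=\ell$, let
\[
 \Lambda_n(t)=\int_0^1\ell_nQ^2\min\{|t|\ell_nQ,1\}\,du .
\]
Thus $\delta_n=\Lambda_n(n^{-1/2})$, and $\Lambda_n(t)$ increases with $n$. Under Assumptions \ref{asm:class} and \ref{asm:CLT} the function $Q$ is bounded below near $0$, and so
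\begin{equation}\label{Lam}
 \delta_n\ge cn^{-1/2},\qquad \Lambda_n(t)\le\delta_n\max\{1,|t|\sqrt n\},\qquad \lim_{t\to0}\Lambda_\infty(t)=0 .
\end{equation}

We use two standard covariance inequalities, due to Ibragimov and Davydov and to Rio; see \cite[Chapter 1]{Rio17}.

\begin{lem}\label{lem:cov}
Let Assumption \ref{asm:class} hold. Suppose that $U$ and $U'$ are complex random variables, measurable with respect to $\sigma(X_i,\,i\le j)$ and $\sigma(X_i,\,i\ge j+k)$ respectively. Then for $2<q\le\infty$,
\[
 |E[UU']-E[U]E[U']|\le C\alpha(k)^{1-2/q}\|U\|_q\|U'\|_q ,
\]
where $C$ is absolute. Moreover, $|\Cov(X_0,X_k)|\le4\int_0^{a_k}Q^2\,du$ for all $k\ge0$.
\end{lem}

Under Assumption \ref{asm:CLT} it follows that
\begin{equation}\label{Vinc}
 V_{k+1}-V_k=\sum_{|i|\le k}\Cov(X_0,X_i)\longrightarrow\sigma^2,\qquad\text{and}\qquad ck\le V_k\le Ck\quad\text{for all }k\ge1 .
\end{equation}
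(No $V_k$ can vanish, since otherwise $V_{jk}=0$ for every $j$.) For short sums we rely on Rio's version of the Lindeberg method.

\begin{lem}[\cite{Rio95}; see also {\cite[Chapter 4]{Rio17}}]\label{lem:Rio}
Let Assumption \ref{asm:class} hold with $E[X_0^2]<\infty$. There is an absolute constant $C$ such that for all $k\ge1$ and $t\in\R$,
\[
 \big|e^{V_kt^2/2}\vp_k(t)-1\big|\le C\,k\,t^2\,\Lambda_k(t)\,\exp\Big(\frac{t^2}{2}\max_{j\le k}V_j\Big).
\]
\end{lem}

\begin{rem}
Rio's inequality is stated for sequences that need not be stationary. We apply it to $X_1,\dots,X_k$ extended by zeros. The mixing coefficients of that sequence vanish from lag $k$ on, so $\ell_k$ appears in place of $\ell$. Rio's normalization replaces $\ell(u)$ by $\ell(u/2)$, which affects only the constant because $Q$ is nonincreasing.
\end{rem}

The last tool is an elementary fact about linear recurrences, proved in Appendix \ref{app:rec}.

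\begin{lem}\label{lem:rec}
For each integer $r\ge2$ there are $\eta_0,C>0$ with the following property. Let $|c_k|\le\eta\le\eta_0$ for $1\le k<r$, and let $(u_j)_{j\ge0}$ be complex numbers with $|u_j|\le1$ and
\[
 \Big|u_j-u_{j-1}-\sum_{k=1}^{r-1}c_ku_{j-k-1}\Big|\le\theta\qquad\text{for all }j\ge r.
\]
Then there is a complex number $\lambda$ such that $|u_j-\lambda u_{j-1}|\le C(\theta+\eta^r)$ for all $j\ge r^2$.
\end{lem}

\section{Upper bound on rates of convergence}

In this section, up to Section \ref{sec:mom}, Assumptions \ref{asm:class}--\ref{asm:poly} are in force. After decreasing $p$ if necessary, we may assume that $2<p\le3$. We fix $\e=(p-2)/20$ and note that
\begin{equation}\label{exps}
 0<\e\le\tfrac1{20},\qquad p\big(\tfrac14-\e\big)\ge\tfrac12+2\e,\qquad p\big(\tfrac12-2\e\big)\ge1+4\e .
\end{equation}
We start from Esseen's smoothing inequality.

\begin{thm}[{\cite[Section XVI.3]{Fel}}]\label{th:Esseen}
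There is an absolute constant $C$ such that for every $t_0>0$,
\[
 \Delta_n\le C\int_0^{t_0}\big|\vp_n(t)-e^{-V_nt^2/2}\big|\,\frac{dt}t+\frac{C}{t_0\sqrt{V_n}} .
\]
\end{thm}

We split the integral at $n^{-1/8}$ and treat the two parts separately.

\begin{prop}\label{prop:low}
For all large $n$ and $0<t\le n^{-1/8}$,
\[
 \big|\vp_n(t)-e^{-V_nt^2/2}\big|\le Cnt^2\Lambda_n(t)e^{-cnt^2}+Cn^{-1/2-\e}\ind{t>n^{-1/2}} .
\]
\end{prop}

\begin{prop}\label{prop:high}
There is $t_0>0$ such that for all large $n$,
\[
 \int_{n^{-1/8}}^{t_0}|\vp_n(t)|\,\frac{dt}t\le Cn^{-1/2-\e/8}\log n .
\]
\end{prop}

Before proving the propositions, we check that they imply the theorem.

\begin{proof}[Proof of Theorem \ref{th:upper}]
Apply Theorem \ref{th:Esseen} with the $t_0$ of Proposition \ref{prop:high}. By Proposition \ref{prop:low} and \eqref{Lam}, the integral over $(0,n^{-1/8}]$ is at most
\[
 C\delta_n\int_0^\infty s\max\{1,s\}e^{-cs^2}\,ds+Cn^{-1/2-\e}\log n .
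\]
The rest of the integral is $o(n^{-1/2})$, by Proposition \ref{prop:high} and \eqref{Vinc}. Since $\delta_n\ge cn^{-1/2}$, this gives $\Delta_n\le C\delta_n$ for large $n$. Enlarging $C$ takes care of the remaining $n$.
\end{proof}

The first proposition is proved by a block expansion in the style of Tikhomirov \cite{Tik} and Heinrich \cite{Hei}. We use the expansion only to show that the characteristic function grows geometrically in the number of blocks. The ratio is then read off from Lemma \ref{lem:Rio}, which avoids any loss from the block length.

\begin{proof}[Proof of Proposition \ref{prop:low}]
For $t\le n^{-1/2}$ the claim follows from Lemma \ref{lem:Rio} and \eqref{Vinc}. So let $n^{-1/2}<t\le n^{-1/8}$ and put $m=\lceil t^{-2}n^{-\e}\rceil$. For large $n$,
\begin{equation}\label{mprop}
 n^{-\e}\le mt^2\le2n^{-\e},\qquad \max\{n^{1/4-\e},1/t\}\le m\le2n^{1-\e},
\end{equation}
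and \eqref{exps} gives $\alpha(m)\le Cn^{-1/2-2\e}$. Write $n=n_0+Nm$ with $0\le n_0<m$, and define
\[
 \Pi_j=e^{itS_{n_0+jm}},\qquad u_j=E[\Pi_j],\qquad Y_j=\Pi_j/\Pi_{j-1}-1 .
\]
The variable $Y_j$ depends only on the $j$-th block of length $m$. It satisfies $|Y_j|\le2$ and $E|Y_j|\le t\sqrt{V_m}\le Cn^{-\e/2}$.

Fix an integer $r\ge4/\e$. Repeated use of $\Pi_i=\Pi_{i-1}+Y_i\Pi_{i-1}$ gives, for $j\ge r$,
\begin{equation}\label{expand}
 \Pi_j=\Pi_{j-1}+\sum_{k=1}^{r-1}Y_j\cdots Y_{j-k+1}\,\Pi_{j-k-1}+Y_j\cdots Y_{j-r+1}\,\Pi_{j-r}.
\end{equation}
Block $j-k$ does not occur in the $k$-th term of the sum. By Lemma \ref{lem:cov}, the expectation of that term is therefore $c_ku_{j-k-1}+O(\alpha(m))$, where $c_k=E[Y_1\cdots Y_k]=O(n^{-\e/2})$. In the last term of \eqref{expand} we bound every second factor $Y_i$ by $2$ and apply Lemma \ref{lem:cov} to the moduli of the others. This shows that its expectation is $O(n^{-\e r/4}+\alpha(m))$. Hence Lemma \ref{lem:rec} applies with $\eta=Cn^{-\e/2}$ and $\theta=Cn^{-1/2-2\e}$, and there is $\lambda$ such that
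\begin{equation}\label{geom}
 u_j=\lambda u_{j-1}+O(n^{-1/2-2\e})\qquad\text{for all }j\ge j_0:=r^2 .
\end{equation}

To identify $\lambda$, let $k_0=n_0+j_0m$. For large $n$ we have $k_0\le n$, and $k_0t^2=O(n^{-\e})$. Lemma \ref{lem:Rio} gives
\[
 \vp_k(t)=\exp\big(-V_kt^2/2+O(mt^2\Lambda_n(t))\big)=1+o(1)\qquad\text{for }k\le k_0 .
\]
Taking $j=j_0$ in \eqref{geom}, we find that
\begin{equation}\label{lambda}
 \lambda=\exp\Big(-\frac{t^2}2(V_{k_0}-V_{k_0-m})+O\big(mt^2\Lambda_n(t)+n^{-1/2-2\e}\big)\Big).
\end{equation}
By \eqref{Lam}, \eqref{Vinc} and \eqref{mprop}, the exponent equals $-mt^2(\sigma^2/2+o(1))$. Thus $1-|\lambda|\ge cn^{-\e}$, and iterating \eqref{geom} yields
\begin{equation}\label{iter}
 \vp_n(t)=u_N=\lambda^{N-j_0}u_{j_0}+O(n^{-1/2-\e}).
\end{equation}

Next we compare $V_n$ with $\widetilde V=V_{k_0}+(N-j_0)(V_{k_0}-V_{k_0-m})$. By \eqref{Vinc} and Lemma \ref{lem:cov}, any two of the increments $V_{k+1}-V_k$ with $m\le k<n$ differ by at most
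\[
 2\sum_{m<i<n}|\Cov(X_0,X_i)|\le8\int_0^{a_m}\ell_nQ^2\,du .
\]
For $u<a_m$ we have $\ell_n(u)\ge m\ge1/t$, and also $Q(u)\ge c$ once $n$ is large. The last integral is therefore at most $C\Lambda_n(t)$, so $|\widetilde V-V_n|\le Cn\Lambda_n(t)$. Since $N\le n/m\le n^{1+\e}t^2$, we conclude from \eqref{lambda} and \eqref{iter} that
\[
 \vp_n(t)=e^{-V_nt^2/2+z}+O(n^{-1/2-\e}),\qquad\text{where }|z|\le Cnt^2\big(\Lambda_n(t)+n^{-1/2-\e}\big).
\]
Here $z=o(nt^2)$ uniformly in $t$, by \eqref{Lam}. The proposition now follows from $|e^z-1|\le|z|e^{|z|}$ and $V_n\ge cn$.
\end{proof}

For the high frequencies we need to know that $\vp_k(t)$ decays in $k$, at least on average, even when $t$ is fixed.

\begin{lem}\label{lem:core}
There is $t_0>0$ such that for all $0<t\le2t_0$ and $M\ge1$,
\[
 \frac1M\sum_{k=0}^{M-1}|\vp_k(t)|^2\le C(Mt^2)^{-1+\e}.
\]
\end{lem}

We postpone the proof and first show how the lemma is used.

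\begin{proof}[Proof of Proposition \ref{prop:high}]
Let $t_0$ be as in Lemma \ref{lem:core}, and put
\[
 M=\lfloor n/4\rfloor,\qquad g=\lceil n^{1/2-2\e}\rceil,\qquad G=\sqrt g .
\]
Then $1/G\le n^{-1/8}$, and $\alpha(g)\le Cn^{-1-4\e}$ by \eqref{exps}. We will prove that every interval $J=[\tau,\tau+1/G]$ contained in $[n^{-1/8},2t_0]$ satisfies
\begin{equation}\label{L2}
 \int_J|\vp_n(t)|^2\,dt\le C\beta,\qquad\text{where }\beta=G^{-1}n^{-1-\e/4}.
\end{equation}
By the Cauchy--Schwarz inequality this gives $\int_J|\vp_n(t)|\,t^{-1}dt\le C(\tau G)^{-1}n^{-1/2-\e/8}$. Summing over $\tau=n^{-1/8}+j/G\le t_0$ then proves the proposition.

For $0\le k<M$ we split the translated sum as $S_{n+k}-S_k=A_k+Z+B_k+\Gamma$, where
\[
 A_k=S_M-S_k,\qquad Z=S_{n-g}-S_{M+g},\qquad B_k=S_{n+k}-S_n,
\]
and $\Gamma=(S_{M+g}-S_M)+(S_n-S_{n-g})$ is the sum over two gaps of length $g$. Neither $Z$ nor $\Gamma$ depends on $k$. Each translated sum has the law of $S_n$, so
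\begin{equation}\label{shift}
 \vp_n(t)=E\big[H(t)e^{itZ}e^{it\Gamma}\big],\qquad\text{where }H(t)=\frac1M\sum_{k=0}^{M-1}e^{it(A_k+B_k)} .
\end{equation}

We first record two estimates. For $k\le k'$, the differences $A_k-A_{k'}$ and $B_{k'}-B_k$ both have the law of $S_{k'-k}$, and they involve indices more than $g$ apart. By Lemmas \ref{lem:cov} and \ref{lem:core}, it follows that for $t\in J$,
\begin{equation}\label{H2}
 E[|H(t)|^2]\le\frac1{M^2}\sum_{k,k'=0}^{M-1}\big|\vp_{|k-k'|}(t)\big|^2+C\alpha(g)\le Cn^{-3(1-\e)/4}.
\end{equation}
Also, $Z$ has the law of $S_{n'}$ with $n'=n-M-2g\in[n/2,n]$. Proposition \ref{prop:low} shows that $|\vp_{n'}(s)|\le Ce^{-cns^2}+Cn^{-1/2}$ for $|s|\le1/G$, and hence
\begin{equation}\label{mid}
 \int_{-1/G}^{1/G}|\vp_{n'}(s)|\,ds\le Cn^{-1/2}.
\end{equation}

For $b\in L^2(J)$, with norm $\|b\|$, define the random function
\[
 \Psi_b(y)=\int_Jb(t)H(t)e^{itZ}e^{i(t-\tau)y}\,dt,\qquad y\in\R .
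\]
By \eqref{shift}, $\int_Jb\,\vp_n\,dt=E[e^{i\tau\Gamma}\Psi_b(\Gamma)]$. We begin by bounding $\Psi_b$ at a deterministic point. The product $H(t)\overline{H(t')}e^{i(t-t')Z}$ is an average of terms
\[
 e^{i(tA_k-t'A_{k'})}\cdot e^{i(t-t')Z}\cdot e^{i(tB_k-t'B_{k'})} .
\]
The three factors have modulus one and are separated by the two gaps. We apply Lemma \ref{lem:cov} twice to factorize the expectation, and once more to recombine the outer factors. This gives
\[
 E\big[H(t)\overline{H(t')}e^{i(t-t')Z}\big]=\vp_{n'}(t-t')\,E\big[H(t)\overline{H(t')}\big]+O(\alpha(g)).
\]
Using \eqref{H2}, \eqref{mid} and $2|b(t)b(t')|\le|b(t)|^2+|b(t')|^2$, we obtain for every $y\in\R$ that
\begin{align}
 E[|\Psi_b(y)|^2]&\le C\int_J\int_J|b(t)b(t')|\Big(n^{-3(1-\e)/4}|\vp_{n'}(t-t')|+\alpha(g)\Big)\,dt\,dt'\notag\\
 &\le C\|b\|^2\big(n^{-5/4+3\e/4}+\alpha(g)/G\big)\le C\beta\|b\|^2.\label{fixedy}
\end{align}
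The last step uses $G\le2n^{1/4-\e}$.

The random point $\Gamma$ may depend on $\Psi_b$ in an arbitrary way, but $\Psi_b$ varies only on the scale $G$. Indeed, $\Psi_b'=\Psi_{b_1}$ with $b_1(t)=i(t-\tau)b(t)$, and $\|b_1\|\le\|b\|/G$. For $I_j=[jG,(j+1)G)$, Minkowski's inequality and \eqref{fixedy} give
\[
 \Big\|\sup_{y\in I_j}|\Psi_b(y)|\Big\|_2\le\|\Psi_b(jG)\|_2+\int_{I_j}\|\Psi_{b_1}(y)\|_2\,dy\le C\sqrt\beta\,\|b\| .
\]
Since $E[\Gamma^2]\le4V_g\le CG^2$, the Cauchy--Schwarz inequality shows that
\[
 \sum_{j\in\Z}P(\Gamma\in I_j)^{1/2}\le\Big(\sum_{j\in\Z}\frac1{1+j^2}\Big)^{1/2}\Big(\sum_{j\in\Z}(1+j^2)P(\Gamma\in I_j)\Big)^{1/2}\le C .
\]
Therefore
\[
 \Big|\int_Jb\,\vp_n\,dt\Big|\le\sum_{j\in\Z}E\Big[\ind{\Gamma\in I_j}\sup_{y\in I_j}|\Psi_b(y)|\Big]\le C\sqrt\beta\,\|b\| .
\]
The choice $b=\overline{\vp_n}$ proves \eqref{L2}.
\end{proof}

It remains to prove Lemma \ref{lem:core}. We use a doubling argument for moments of the kind introduced by Ibragimov \cite{Ibr}, run in $L^2$ and $L^p$ at the same time. The $L^p$ step needs a long gap but ignores phases. The $L^2$ step has to keep the phases, but thanks to the $L^p$ bound it needs only a gap of fixed length.

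\begin{proof}[Proof of Lemma \ref{lem:core}]
Let $(X_k')$ be an independent copy of $(X_k)$, and let $\widetilde S_k$ be the partial sums of $X_k-X_k'$. The mixing coefficients of this difference sequence are at most $2\alpha(k)$ \cite[Theorem 5.1]{Bra}, and $E[e^{it\widetilde S_k}]=|\vp_k(t)|^2$. For an interval $I$ of nonnegative integers, put
\[
 T(I)=\sum_{k\in I}e^{it\widetilde S_k},\qquad T_M=T([0,M)),\qquad \Sigma_M=\sum_{k=0}^{M-1}|\vp_k(t)|^2 .
\]
The modulus $|T(I)|$ depends only on the variables with indices in $I$, and it has the law of $|T_{|I|}|$. From $E[|T_M|^2]=\sum_{|k|<M}(M-|k|)\,|\vp_{|k|}(t)|^2$ we get
\begin{equation}\label{TS}
 E[|T_M|^2]\le2M\Sigma_M\le E[|T_{2M}|^2]\le4E[|T_M|^2].
\end{equation}

We will choose constants $K\ge1$, $\eta\in(0,1)$, $g_0$, $K'$ and $t_0$, in this order. Let
\[
 M_0=\lceil K't^{-2}\rceil,\qquad h(M)=\eta M_0(M/M_0)^{(1+\e)/2}.
\]
We claim that for $0<t\le2t_0$ and all $M=2^jM_0$ with $j\ge0$,
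\begin{equation}\label{claim}
 \|T_M\|_2\le h(M)\qquad\text{and}\qquad\|T_M\|_p\le Kh(M).
\end{equation}
By \eqref{TS}, the claim gives $\Sigma_M/M\le2(M/M_0)^{-1+\e}$ for these $M$. The lemma follows, because $\Sigma_M$ is increasing in $M$ and the case $M<M_0$ is trivial.

Suppose that \eqref{claim} holds for some $M$, and write $h=h(M)$. We take $t_0$ so small that $\eta^2M_0\ge1$, and then $\sqrt M\le h\le\eta M$. For an integer $g\ge1$, let $I=[0,M)$ and $I'=[M+g,2M+g)$. Then
\begin{equation}\label{split}
 |T_{2M}-T(I)-T(I')|\le2g .
\end{equation}

\emph{The $L^p$ step.} Take $g=\lceil h\rceil\le2h$, and put $x=|T(I)|$ and $y=|T(I')|$. Both are at most $M$. Since $p\le3$,
\[
 (x+y)^p\le x^p+y^p+12(x^{p-1}y+xy^{p-1}).
\]
By Lemma \ref{lem:cov}, together with $p-1\le2$ and $M\le h^2$,
\[
 E[x^{p-1}y]\le h^p+Cg^{-p}M^p\le Ch^p,
\]
and the same holds for $E[xy^{p-1}]$. Hence $\|T_{2M}\|_p\le(2K^p+C)^{1/p}h+4h$, where $C$ depends only on the constant in Assumption \ref{asm:poly}. As $p>2$, we can fix $K$ so large that this is at most $\sqrt2Kh\le Kh(2M)$.

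\emph{The $L^2$ step.} Now take $g=g_0$. We have $\overline{T(I)}\,T(I')=Ue^{it\Gamma}U'$, where
\[
 U=\sum_{k\in I}e^{it(\widetilde S_{M-1}-\widetilde S_k)},\qquad
 \Gamma=\widetilde S_{M+g_0}-\widetilde S_{M-1},\qquad
 U'=\sum_{k\in I'}e^{it(\widetilde S_k-\widetilde S_{M+g_0})}.
\]
The variables $U$ and $U'$ are separated by more than $g_0$ indices, and their $L^p$ norms are at most $Kh$. By \eqref{TS}, $E[U]=E[U']=\Sigma_M\le2h^2/M\le2\eta h$. H\"older's inequality and Lemma \ref{lem:cov} therefore give
\[
 \big|E[Ue^{it\Gamma}U']\big|\le4\eta^2h^2+CK^2h^2\zeta,\qquad\text{where }\zeta=\alpha(g_0)^{1-2/p}+\|e^{it\Gamma}-1\|_{p/(p-2)}.
\]
Combining this with \eqref{split} and $h\ge\eta M_0$, we obtain
\[
 \frac{\|T_{2M}\|_2}{h}\le\big(2+8\eta^2+CK^2\zeta\big)^{1/2}+\frac{2g_0}{\eta M_0}.
\]
Fix $\eta$ small and then $g_0$ large, so that $2+8\eta^2+CK^2\alpha(g_0)^{1-2/p}<2^{1+\e}$. The law of $\Gamma$ does not depend on $M$, so the remaining terms tend to $0$ as $t\to0$, uniformly in $M$. For small $t_0$ we thus have $\|T_{2M}\|_2\le2^{(1+\e)/2}h=h(2M)$.

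\emph{The initial scale.} For fixed $K'$, Lemma \ref{lem:Rio}, \eqref{Lam} and \eqref{Vinc} show that $|\vp_k(t)|^2\le e^{-ckt^2}+o(1)$ as $t\to0$, uniformly in $k\le M_0$. By \eqref{TS},
\[
 M_0^{-2}E[|T_{M_0}|^2]\le C/K'+o(1),
\]
with $C$ independent of $K'$. Choose $K'$ large and then $t_0$ small, so that the right side is at most $\eta^p$. Since $|T_{M_0}|\le M_0$, both $\|T_{M_0}\|_2$ and $\|T_{M_0}\|_p$ are then at most $\eta M_0=h(M_0)$. This starts the induction and proves \eqref{claim}.
\end{proof}

\subsection{Upper bounds under moment conditions}\label{sec:mom}

We now deduce Corollary \ref{cor:BE} and the first part of Corollary \ref{cor:Tik}. Take $a_k=\alpha(k)$ for $k\ge1$, and let $Q$ be the quantile function of $|X_0|$. We will use the elementary bound
\begin{equation}\label{ellmom}
 \int_0^1\ell^r\,du\le r\sum_{k\ge0}(k+1)^{r-1}a_k,\qquad r\ge1.
\end{equation}

\begin{proof}[Proof of Corollary \ref{cor:BE}]
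By Theorem \ref{th:upper} and \eqref{monotone}, it is enough to check Assumption \ref{asm:poly} and the finiteness of $\int\ell^2Q^3$. These imply the integrability in Assumption \ref{asm:CLT}, because $\ell Q^2\le\ell+\ell^2Q^3$.

Case (1) follows from \eqref{ellmom} with $r=2$. In case (2), let $r=2q/(q-3)>2$. The hypothesis says that the series in \eqref{ellmom} converges. Since $a_k$ is monotone, this implies $a_k=O(k^{-r})$, and H\"older's inequality gives $\int\ell^2Q^3\le(\int\ell^r)^{2/r}(\int Q^q)^{3/q}<\infty$.

In case (3) we have $\ell(u)\le C\log(e/u)$. The set where $Q(u)\le u^{-1/4}$ contributes a finite amount to $\int\ell^2Q^3$. On its complement $\ell\le C\log(e+Q)$, so the contribution is at most $CE[|X_0|^3\log^2(e+|X_0|)]$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Tik}(1)]
Again $\ell(u)\le C\log(e/u)$, and $\int\ell Q^2<\infty$ by H\"older's inequality. Since $\min\{x,1\}\le x^\gamma$,
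\[
 \delta_n\le n^{-\gamma/2}\int_{n^{-2}}^1\ell^{1+\gamma}Q^{2+\gamma}\,du+\int_0^{n^{-2}}\ell\, Q^2\,du .
\]
On $(n^{-2},1)$ the ratio $\ell/\log n$ is bounded, and it tends to zero pointwise. By dominated convergence the first term is $o(n^{-\gamma/2}\log^{1+\gamma}n)$. By H\"older's inequality the second is $O(n^{-2\gamma/(2+\gamma)}\log n)=o(n^{-\gamma/2})$. Now apply Theorem \ref{th:upper}.
\end{proof}

\section{Lower bound on rates of convergence}

Ahn and Peterson \cite[Theorem 4.1]{AP}, building on \cite{HB}, bound the error in the CLT for independent summands from below by the absolute value of the sum of their third moments, minus terms of higher order. We need an estimate of this kind that survives averaging over a random environment, in which both the quenched variance and the third moments fluctuate. It is enough for us to have it for one conveniently chosen law of the summands.

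\begin{lem}\label{lem:xi}
There are a bounded random variable $\xi$ with mean $0$ and variance $1$, and a constant $c>0$, such that for $0\le y\le3$,
\[
 E[e^{iy\xi}]=R(y)e^{-i\vartheta(y)}\qquad\text{with}\qquad R(y)\ge e^{-y^2/2},\qquad cy^3\le\vartheta(y)\le y^2/9 .
\]
\end{lem}

\begin{proof}
Let $\xi$ be a standardized Binomial$(N,1/10)$ variable. The third and fourth cumulants of a standardized Bernoulli$(1/10)$ variable are $8/3$ and $46/9$, and both are positive. As $N\to\infty$ we therefore have, uniformly in $y\in[0,3]$,
\[
 \log R(y)=-\frac{y^2}2+\frac{46}{9}\cdot\frac{y^4}{24N}\big(1+O(N^{-1})\big),\qquad
 \vartheta(y)=\frac83\cdot\frac{y^3}{6\sqrt N}\big(1+O(N^{-1})\big).
\]
Any sufficiently large $N$ will do.
\end{proof}

\begin{thm}\label{th:reverse}
Let $\w=(w_j)$ be a random finite collection of nonnegative weights with $E[\sum_jw_j^2]=1$. Let $(\xi_j)$ be independent copies of the variable $\xi$ in Lemma \ref{lem:xi}, independent of $\w$, and put $W=\sum_jw_j\xi_j$. Then there is an absolute constant $c>0$ such that
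\[
 \sup_x|P(W\le x)-\Phi(x)|\ge c\,E\Big[\sum_j\min\{w_j^3,w_j^2\}\Big].
\]
\end{thm}

\begin{proof}
Write $E_\w$ for the conditional expectation given $\w$, and let $D=\sum_j\min\{w_j^3,w_j^2\}$. Fix $s\in[1/2,1]$ and put $v=s^2\sum_jw_j^2$, so that $E[v]=s^2$ and $D\le4v$. Let
\[
 L(v)=e^{-s^2/2}\Big(1-\frac{v-s^2}2\Big)
\]
be the tangent to the convex function $e^{-v/2}$ at $v=s^2$. We claim that for every $\w$,
\begin{equation}\label{quenched}
 E_\w[\cos(sW)-\sin(sW)]\ge L(v)+cD .
\end{equation}

Suppose first that $v\le9$. Then $sw_j\le3$ for every $j$. By Lemma \ref{lem:xi}, $E_\w[e^{isW}]=Re^{-i\Theta}$ with $R\ge e^{-v/2}$ and $cD\le\Theta\le1$. Since $\cos\Theta+\sin\Theta\ge1+\Theta/3$ on $[0,1]$, the left side of \eqref{quenched} is
\[
 R(\cos\Theta+\sin\Theta)\ge e^{-v/2}+e^{-9/2}\Theta/3\ge L(v)+cD .
\]
If instead $v>9$, then $L(v)\le e^{-1/2}(3-v)/2\le-0.2\,v$, while the left side of \eqref{quenched} is at least $-\sqrt2\ge-0.16\,v$. The difference is at least $0.04\,v\ge0.01\,D$. This proves \eqref{quenched}.

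Because $L$ is affine, $E[L(v)]=e^{-s^2/2}$. This is the value of $E[\cos(s\mathcal N)-\sin(s\mathcal N)]$ for a standard normal variable $\mathcal N$. Let $\rho$ be a smooth probability density on $\R$ supported in $[1/2,1]$, and set
\[
 f(x)=\int\rho(s)(\cos sx-\sin sx)\,ds .
\]
Averaging \eqref{quenched} over $\w$ and $s$ gives $E[f(W)]-E[f(\mathcal N)]\ge cE[D]$. On the other hand, $f$ is a Schwartz function, and integration by parts bounds this difference by $\|f'\|_{L^1}\sup_x|P(W\le x)-\Phi(x)|$.
\end{proof}

We now construct the environment to which this theorem is applied.

\begin{proof}[Proof of Theorem \ref{th:lower}]
Let $\w$ be a Poisson process on $\Z\times(0,1)$ whose intensity is the product of counting measure and $du/(2\ell(u))$. We call a point $z=(j,u)$ of $\w$ a \emph{trap} with \emph{label} $u_z=u$, and we say that it \emph{covers} the sites $j,\dots,j+\ell(u)-1$. The labels of the traps covering a given site form a Poisson process of intensity $du/2$ on $(0,1)$. Among these traps, the one with the smallest label is said to be \emph{visible} at that site. Attach to the traps independent copies $\xi_z$ of $\xi$, let $K=\|\xi\|_\infty$, and define
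\[
 X_k=\begin{cases}Q(u_z)\,\xi_z/K&\text{if the trap $z$ is visible at }k,\\ 0&\text{if no trap covers }k.\end{cases}
\]

We first verify the assumptions. The sequence is strictly stationary and centered. If $|X_0|>Q(u)$, then some trap with label less than $u$ covers $0$, and this has probability at most $u/2$. For $k\ge1$, let $F_k$ be the event that some trap covers both $0$ and $k$. Since $\ell(u)>k$ exactly when $u<a_k$,
\[
 P(F_k)\le\int_0^1\frac{(\ell(u)-k)_+}{2\ell(u)}\,du\le\frac{a_k}2 .
\]
Conditionally on $F_k^c$, the families $(X_i)_{i\le0}$ and $(X_i)_{i\ge k}$ are functions of disjoint parts of the marked Poisson process, so they are independent. Decomposing a covariance of indicators according to whether $F_k$ occurs, we get $\alpha(k)\le2P(F_k)\le a_k$. Thus Assumption \ref{asm:class} holds.

Let $N_z$ be the number of sites in $[1,n]$ at which $z$ is visible. Then
\[
 S_n=K^{-1}\sum_zQ(u_z)N_z\,\xi_z,\qquad V_n=K^{-2}E\Big[\sum_zQ(u_z)^2N_z^2\Big].
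\]
As $N_z^2\ge N_z$, we have $V_n\ge nE[X_0^2]$, and $E[X_0^2]=K^{-2}\int_0^1Q^2e^{-u/2}\,du/2>0$. Hence Assumption \ref{asm:CLT} holds, and $V_n\le Cn$ by \eqref{Vinc}.

Given $\w$, the sum $S_n$ has independent terms, and at most $n$ of them are nonzero. Apply Theorem \ref{th:reverse} with the weights $w_z=Q(u_z)N_z/(K\sqrt{V_n})$. Writing $\psi(y)=\min\{y^3,y^2\}$ and using the Mecke equation \cite[Theorem 4.1]{LP}, we obtain
\begin{equation}\label{mecke}
 \Delta_n\ge c\,E\Big[\sum_z\psi\Big(\frac{Q(u_z)N_z}{\sqrt n}\Big)\Big]
 =c\int_0^1\sum_{j\in\Z}E\Big[\psi\Big(\frac{Q(u)N_{(j,u)}}{\sqrt n}\Big)\Big]\frac{du}{2\ell(u)} .
\end{equation}
In the last expression, $N_{(j,u)}$ is computed after adding the trap $(j,u)$ to $\w$.

Fix $u$. For $1\le r\le\ell_n(u)$, exactly $\ell(u)+n+1-2r$ choices of $j$ make $(j,u)$ cover at least $r$ sites of $[1,n]$. Hence at least $\max\{\ell(u),n\}$ choices make it cover some number $h\ge\ell_n(u)/2$ of these sites. The added trap is visible at each of them with probability $e^{-u/2}\ge1/2$. Thus $E[N_{(j,u)}]\ge h/2$, and since $N_{(j,u)}\le h$ we get $P(N_{(j,u)}\ge h/4)\ge1/3$. Finally, $\max\{\ell,n\}/\ell=n/\ell_n$, so \eqref{mecke} gives
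\[
 \Delta_n\ge c\int_0^1\frac n{\ell_n}\,\psi\Big(\frac{\ell_nQ}{\sqrt n}\Big)\,du=c\,\delta_n . \qedhere
\]
\end{proof}

\subsection{Lower bound for exponential mixing}

It remains to show that the logarithms in Theorem \ref{th:Tik} are needed. We do this by placing traps of the critical size along a sparse sequence of scales.

\begin{proof}[Proof of Corollary \ref{cor:Tik}(2)]
Take $a_k=e^{-k}$, so that $\ell(u)=\lceil\log(1/u)\rceil$. Choose $n_1<n_2<\cdots$ with $n_1$ large and $\e_{n_j}\le4^{-j}$. Put
\[
 q_j=\frac{\sqrt{n_j}}{\log n_j},\qquad u_j=2^{-j}q_j^{-(2+\gamma)},\qquad Q(u)=\sum_{j\ge1}q_j\ind{u<u_j}.
\]
By Minkowski's inequality, $\|Q\|_{L^{2+\gamma}}\le\sum_j2^{-j/(2+\gamma)}<\infty$, and so $0<\int\ell Q^2<\infty$. The sequence provided by Theorem \ref{th:lower} therefore satisfies the hypotheses of Theorem \ref{th:Tik}. For $u<u_j$ we have $Q(u)\ge q_j$ and $\ell_{n_j}(u)\ge\frac12\log n_j$. Restricting the integral in \eqref{rate} to these $u$, we find that
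\[
 \Delta_{n_j}\ge c\,\delta_{n_j}\ge\frac c4\,u_jq_j^2\log n_j=\frac c4\,2^{-j}\,n_j^{-\gamma/2}\log^{1+\gamma}n_j .
\]
Since $2^{-j}/\e_{n_j}\ge2^j$, the result follows.
\end{proof}

\appendix
\section{A perturbed linear recurrence}\label{app:rec}

\begin{proof}[Proof of Lemma \ref{lem:rec}]
Consider the polynomial $\chi(z)=z^r-z^{r-1}-\sum_{k=1}^{r-1}c_kz^{r-1-k}$. When all the $c_k$ vanish, it equals $(z-1)z^{r-1}$, which has a simple root at $1$. By the implicit function theorem, if $\eta_0$ is small then $\chi$ has a root $\lambda=1+O(\eta)$. Dividing by $z-\lambda$ gives
\[
 \chi(z)=(z-\lambda)\Big(z^{r-1}-\sum_{k=1}^{r-1}e_kz^{r-1-k}\Big)\qquad\text{with }e_k=O(\eta).
\]
Put $v_j=u_j-\lambda u_{j-1}$ for $j\ge1$, so that $|v_j|\le3$. Comparing coefficients in the factorization, we see that for $j\ge r$,
\[
 v_j-\sum_{k=1}^{r-1}e_kv_{j-k}=u_j-u_{j-1}-\sum_{k=1}^{r-1}c_ku_{j-k-1}.
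\]
Hence $|v_j|\le\theta+C_1\eta\max_{1\le k<r}|v_{j-k}|$, with $C_1$ depending only on $r$. If $C_1\eta_0\le1/2$, induction on $i$ gives $|v_j|\le2\theta+3(C_1\eta)^i$ for all $j\ge\max\{1,ir\}$. The case $i=r$ is the lemma.
\end{proof}

\end{document}
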